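\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bJ}{{\mathbf{J}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bc}{{\mathbf{c}}}
\newcommand{\fC}{{\mathfrak{C}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cLR}{{\mathcal{LR}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

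\begin{document}

\title{Hecke algebras of Weyl groups are cellular over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Iwahori--Hecke algebra of a finite Weyl group $W$ is known to be cellular
when the bad primes for $W$ are invertible in the ground ring. We prove that
no prime has to be inverted: for every weight function with values in an
abelian group $\Gamma$, the algebra is cellular over $\Z[\Gamma]$. Hence
$\Z W$ is cellular, and Specht modules with a unitriangular decomposition
matrix exist in every characteristic. The proof rests on the Schur relations
for leading matrix coefficients, which make Lusztig's asymptotic ring a
unimodular lattice. We order each family of characters so that this lattice
has a cellular basis, and we recognise such a basis by its discriminant.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

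Let $W$ be a finite Weyl group and $\bH$ its generic Iwahori--Hecke algebra.
For symmetric groups, the modular representation theory of $\bH$ is governed
by Specht modules, which are defined over the integers and serve all
characteristics at once. Graham and Lehrer \cite{GrLe} turned this situation
into the axioms of a cellular algebra, and it has been a natural question
since then whether $\bH$ satisfies these axioms for every $W$. In types $A_n$
and $B_n$ it does, over any ring; see \cite{KaLu}, \cite{DJM}, \cite{GrLe}.

Geck \cite{Ge07} obtained a positive answer in all types, on the condition
that the bad primes for $W$ are invertible. In \cite{Ge09} he showed that the
necessary data come from the leading matrix coefficients of the generic
representations, and he covered all parameters, under the same kind of
condition. The other general constructions known to us also avoid bad
characteristic. The graded cellular bases of Hu, Mathas and Rostam \cite{HMR}
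in type $D_n$ need $2$ to be invertible, and the approach through Cherednik
algebras \cite{CGG} works over the complex numbers. To our knowledge, the
question has remained open at $p=2$ in type $D_n$, at $p=2,3$ in types $F_4$,
$E_6$, $E_7$, and at $p=2,3,5$ in type $E_8$. We settle these cases
(Theorem~\ref{main}):

\medskip
\begin{center}
{\em For every finite Weyl group and every weight function with values in an
abelian group $\Gamma$, the algebra $\bH$ is cellular over $\Z[\Gamma]$.}
\end{center}
\medskip

The reason for excluding bad primes in \cite{Ge07}, \cite{Ge09} is that
Lusztig's asymptotic ring $\bJ$ becomes a product of matrix rings once they
are inverted. Matrix units then yield a cellular basis, and two characters in
the same family never have to be compared. At a bad prime, $\bJ$ is not
semisimple, so each family has to be ordered, and the order must suit all
primes simultaneously.

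The idea that we take from \cite{Ge09} is to study $\bJ$ through its
representations by leading matrix coefficients and their Schur relations.
These relations say that $\bJ$ is a self-dual lattice in a product of matrix
algebras. Therefore a triangular system of elements of $\bJ$ is a basis as
soon as its discriminant is a unit, and this discriminant can be read off from
the leading terms. In type $D_n$ the resulting count is the one used by
Brundan and Stroppel \cite{BrSt} for Khovanov's arc algebras. For the largest
family in type $E_8$ we also use the description of $\bJ$ due to
Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}; the calculation is then short
enough to be given in full. A related triangularity phenomenon inside
families, at the level of Grothendieck groups, is Lusztig's ``new basis''
\cite{Lu19}; we do not use it.

Section~\ref{sec2} collects what we need about $\bJ$. In Section~\ref{sec3} we
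define admissible orders on a family, prove two criteria for admissibility
and dispose of the small families. Type $D_n$ is the subject of
Section~\ref{sec4}, and the largest family in type $E_8$ that of
Section~\ref{sec5}. In Section~\ref{sec6} we pass from $\bJ$ to $\bH$.

We end this introduction by fixing notation. Let $S$ be the set of simple
reflections of $W$ and $l$ the length function. Let $\Gamma$ be an abelian
group and $L\colon W\to\Gamma$ a weight function, that is, $L(ww')=L(w)+L(w')$
whenever $l(ww')=l(w)+l(w')$. We write the group ring $A=\Z[\Gamma]$ with
basis $\{\varepsilon^g\}$ and put $v_s=\varepsilon^{L(s)}$. The $A$-algebra
$\bH$ has a basis $\{T_w\mid w\in W\}$, with $T_wT_{w'}=T_{ww'}$ if the
lengths add and $(T_s-v_s)(T_s+v_s^{-1})=0$ for $s\in S$. We denote by $*$ the
$A$-linear anti-involution $T_w\mapsto T_{w^{-1}}$.

\begin{exmp} \label{univ}
Let $\Gamma_0$ be the free abelian group on the conjugacy classes of
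reflections, and let $L_0(s)$ be the class of $s$. For any $L$, the algebra
$\bH$ arises from the algebra attached to $L_0$ by extension of scalars along
a homomorphism $\Z[\Gamma_0]\to\Z[\Gamma]$. If $W$ is irreducible, then
$\Gamma_0\cong\Z$ in types $A$, $D$, $E$, and $\Gamma_0\cong\Z^2$ in types
$B_n$, $F_4$, $G_2$.
\end{exmp}

\section{The asymptotic ring and leading matrix coefficients} \label{sec2}

In Sections~\ref{sec2}--\ref{sec5} we assume that $W$ is irreducible and
$L=L_0$. If $\Gamma_0\cong\Z^2$, we order it lexicographically, with all
$L(s)>0$ and, in type $B_n$, with the generator of the factor
$(\Z/2\Z)^n$ having the larger weight. Lusztig's properties
{\bf P1}--{\bf P15} are known in this setting; see \cite[Remark~2.6]{Ge09} and
the references there.

\subsection{The ring $\bJ$} \label{sub21}
Let $\{\bC_w\}$ be the Kazhdan--Lusztig basis, normalised as in \cite{Ge09},
and let $h_{x,y,z}$ be its structure constants. We have
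$\bC_w^*=\bC_{w^{-1}}$. Let $\Lambda$ be the set of irreducible characters of
$W$. The following facts are proved in \cite[Chap.~18, 21]{Lu03} and
\cite[\S 3, Prop.~4.10, Theorem~5.2]{Ge09}.

\begin{itemize}
\item[(J1)] The ring $\bJ$ has a $\Z$-basis $\{t_w\mid w\in W\}$, an
anti-involution $t_w^*=t_{w^{-1}}$, and a trace form $\tau\colon\bJ\to\Z$ with
$\tau(t_xt_y^*)=\delta_{xy}$. It is the direct sum of the ideals
$\bJ_\bc=\langle t_w\mid w\in\bc\rangle_\Z$, where $\bc$ runs over the
two-sided cells. In types $A$, $D$, $E$, its structure constants are
non-negative.

\item[(J2)] The leading matrix coefficients define representations
$V_\lambda$ ($\lambda\in\Lambda$) of $\bJ$ over $\Q$, and
$\Q\otimes\bJ=\prod_\lambda\End(V_\lambda)$. The Schur relations amount to the
formula
\[ \tau=\sum_{\lambda\in\Lambda}f_\lambda^{-1}\tr_\lambda, \]
where $\tr_\lambda$ is the character of $V_\lambda$ and $f_\lambda$ is a
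positive integer. Each $V_\lambda$ carries a positive definite symmetric form
$\langle\;,\;\rangle$ for which $x^*$ is adjoint to $x$. The characters
$\lambda$ with $\bJ_\bc V_\lambda\neq0$ form the {\em family} $\Lambda_\bc$.

\item[(J3)] There are orthogonal idempotents $e_\fC=e_\fC^*$ with sum $1$, one
for each left cell $\fC$. Here $e_\fC=n_dt_d$, where $d$ is the distinguished
involution in $\fC$ and $n_d=\pm1$. The module $\bJ e_\fC$ has basis
$\{t_w\mid w\in\fC\}$, and $\dim e_\fC V_\lambda$ is the multiplicity of
$\lambda$ in the character of $\fC$.

\item[(J4)] There is a unital $A$-algebra homomorphism
$\phi\colon\bH\to A\otimes\bJ$ with
$\phi(\bC_w)=\sum n_d\,h_{w,d,z}\,t_z$, the sum being over the distinguished
involutions $d$ and the elements $z\sim_\cLR d$. Let
$\iota\colon A\otimes\bJ\to\bH$ be the $A$-linear map $t_w\mapsto\bC_w$. For
$h\in\bH$ and $x\in\bJ_\bc$, the element $h\,\iota(x)-\iota(\phi(h)x)$ is a
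combination of elements $\bC_y$ with $y$ strictly below $\bc$ for $\leq_\cLR$.
\end{itemize}

For $u,u'\in V_\lambda$ we write $u\otimes u'$ for the endomorphism
$w\mapsto\langle u',w\rangle u$. In this way
$\End(V_\lambda)=V_\lambda\otimes V_\lambda$, and $*$ interchanges the two
factors.

\subsection{Reduction at a prime} \label{sub22}
Given a prime $p$, let $\cO$ be the ring of Witt vectors of an algebraic
closure of $\mathbb{F}_p$, and let $\nu$ be its valuation. We put
$\cO\bJ=\cO\otimes\bJ$ and keep the notation $V_\lambda$ after extending
scalars to the field of fractions of $\cO$. Let $z_\lambda$ be the identity
element of the factor $\End(V_\lambda)$. A subset $\Lambda'\subseteq\Lambda$ is
a {\em union of $p$-blocks} if $z=\sum_{\lambda\in\Lambda'}z_\lambda$ lies in
$\cO\bJ$; we then call $B=z\,\cO\bJ$ the algebra of $\Lambda'$.

\begin{rem} \label{schur}
(a) Let $e,e'$ be idempotents of $B$. By (J1), the form $\tau(xy)$ is a
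perfect pairing between $eBe'$ and $e'Be$.

(b) We have $f_\lambda z_\lambda=\sum_w\tr_\lambda(t_w^*)\,t_w\in\bJ$. So, if
$\nu(f_\lambda)=0$, then $\{\lambda\}$ is a $p$-block. Its algebra is self-dual
for $\tr_\lambda$, hence is a maximal order.
\end{rem}

The next result is a version for $\bJ$ of a theorem of Geck and Rouquier
\cite{GeRo}; the localisation in its proof is in the spirit of \cite{Ro}.

\begin{prop} \label{proj}
Two finitely generated projective $\cO\bJ$-modules with the same character
are isomorphic.
\end{prop}

\begin{proof}
The matrix of $\phi$ is block triangular with respect to the two-sided cells.
Let $a$ be the value of the $\mathbf{a}$-function on $\bc$, and multiply the
diagonal block of $\bc$ by $\varepsilon^a$. The entries then lie in
$\Z[\Gamma_{\geq0}]$, and the constant term at $(w,z)$ is the coefficient of
$t_z$ in $t_w\cdot1$. So $\det\phi$ has lowest coefficient $1$, and $\phi$
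becomes an isomorphism over the localisation $A_{(p)}$ of $A$ at the prime
ideal $pA$. Now $\bH/[\bH,\bH]$ is a free $A$-module \cite[\S 8.2]{GePf}, and
$A_{(p)}$ is faithfully flat over $\Z_{(p)}$. Hence $\bJ/[\bJ,\bJ]$ has no
$p$-torsion.

Let $e_1,\ldots,e_r$ represent the conjugacy classes of primitive idempotents
of $\cO\bJ$. The trace of $e_i$ on the $j$th simple module in characteristic
$p$ is $\delta_{ij}$. So the images of the $e_i$ in the free $\cO$-module
$\cO\otimes\bJ/[\bJ,\bJ]$ are linearly independent modulo $p$, and therefore
linearly independent. This means that the characters of the modules
$\cO\bJ e_i$ are linearly independent.
\end{proof}

We shall use this as follows. Let $P_1,\ldots,P_r$ be projective $B$-modules,
and assume that the character of each $Be_\fC$ is a sum of characters of the
$P_i$. Then $P_1\oplus\cdots\oplus P_r$ is a generator.

\section{Admissible orders} \label{sec3}

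Fix a two-sided cell $\bc$ and a total order $<$ on $\Lambda_\bc$. Let $B$ be
either $\bJ_\bc$ or the algebra of a union of $p$-blocks contained in
$\Lambda_\bc$. For a character $\lambda$ of $B$, we set
\begin{align*}
B_{\leq\lambda}&=\{x\in B\mid xV_\mu=0\mbox{ for all }\mu>\lambda\},\\
\gr_\lambda B&=\mbox{image of $B_{\leq\lambda}$ in $\End(V_\lambda)$}.
\end{align*}
Thus $\gr_\lambda B$ is a full lattice and a $B$-bimodule. It is the quotient
of $B_{\leq\lambda}$ by the ideal $B_{<\lambda}$ of those elements which also
annihilate $V_\lambda$.

\begin{defn} \label{adm}
A lattice in $V\otimes V$ is {\em split} if it equals $U\otimes U'$ for
lattices $U,U'\subset V$. The order $<$ is {\em admissible} for $B$ if
$\gr_\lambda B$ is split for every $\lambda$.
\end{defn}

\begin{lem} \label{local}
{\rm (a)} Assume that, for every prime $p$, the set $\Lambda_\bc$ is
partitioned into unions of $p$-blocks for whose algebras the order is
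admissible. Then it is admissible for $\bJ_\bc$.

{\rm (b)} Let $e\in B$ be an idempotent with $BeB=B$. If
$e(\gr_\lambda B)e=U_0\otimes U_0'$ for some lattices $U_0,U_0'$ of subspaces
of $V_\lambda$, then $\gr_\lambda B$ is split.
\end{lem}

\begin{proof}
(a) Let $N=\gr_\lambda\bJ_\bc$ and
$\cM=\{x\in\End(V_\lambda)\mid xN\subseteq N\}$. Both constructions commute
with the flat extension $\Z\to\cO$, and $\cO\otimes N$ can be computed in any
union of $p$-blocks containing $\lambda$. So $\cO\otimes\cM$ is a maximal order
for every $p$. If $U$ is an $\cM$-stable lattice in $V_\lambda$, it follows that
$\cM=\End_\Z(U)$. A lattice in $V_\lambda\otimes V_\lambda$ which is stable
under $\End_\Z(U)$ on the left has the form $U\otimes U'$.

(b) We have $\gr_\lambda B=Be(\gr_\lambda B)eB=BU_0\otimes BU_0'$.
\end{proof}

\begin{prop} \label{cellJ}
Assume that the order is admissible for $\bJ_\bc$. Then there are
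$\bJ$-stable lattices $U_\lambda\subset V_\lambda$, with bases
$\{u_{\mathfrak s}\}$, and a $\Z$-basis
$\{c^\lambda_{\mathfrak{s},\mathfrak{t}}\}$ of $\bJ_\bc$ with the following
properties. We have
$(c^\lambda_{\mathfrak{s},\mathfrak{t}})^*=c^\lambda_{\mathfrak{t},\mathfrak{s}}$,
and if $x\in\bJ$ and
$xu_{\mathfrak s}=\sum_{\mathfrak s'}r_x(\mathfrak s',\mathfrak s)u_{\mathfrak s'}$,
then
\[ x\,c^\lambda_{\mathfrak{s},\mathfrak{t}}\equiv\sum_{\mathfrak s'}
r_x(\mathfrak s',\mathfrak s)\,c^\lambda_{\mathfrak{s}',\mathfrak{t}}
\quad\bmod\ \langle c^\mu_{\mathfrak{u},\mathfrak{v}}\mid\mu<\lambda\rangle_\Z.\]
\end{prop}

\begin{proof}
Put $B=\bJ_\bc$ and write $\gr_\lambda B=U_\lambda\otimes U'$. This lattice is
stable under $*$, so $U'=cU_\lambda$ for some $c\in\Q$. It is also a left
$\bJ$-module, so $U_\lambda$ is $\bJ$-stable. It suffices to lift the elements
$c\,u_{\mathfrak s}\otimes u_{\mathfrak t}$ to $B_{\leq\lambda}$ compatibly with
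$*$, and we do this by induction on $\lambda$. For
$\mathfrak s\neq\mathfrak t$, we lift one of the two transposed elements and
apply $*$ to obtain the other. For $\mathfrak s=\mathfrak t$, let $y$ be any
lift. Then $y-y^*$ is an anti-invariant element of $B_{<\lambda}$. By
induction, $B_{<\lambda}$ has a basis which is permuted by $*$, so
$y-y^*=y'-y'^*$ with $y'\in B_{<\lambda}$. We take the lift $y-y'$.
\end{proof}

We now fix $p$ and let $B$ be the algebra of a union of $p$-blocks. Our first
criterion turns the Schur relations into a numerical test.

\begin{prop} \label{disc}
Let $e=e^*\in B$ be an idempotent with $BeB=B$, and put
$m_\lambda=\dim eV_\lambda$. Suppose that, for each character $\lambda$ of $B$,
we are given
\begin{itemize}
\item an element $x_\lambda\in B_{\leq\lambda}$ which acts on $V_\lambda$ as
$c\,u\otimes u$, for some scalar $c\neq0$ and some $u\in V_\lambda$;
\item a basis $u_1,\ldots,u_{m_\lambda}$ of $eV_\lambda$ which is contained in
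$Bu$.
\end{itemize}
Put $g_\lambda=\nu\bigl(\det(c\langle u_i,u_j\rangle)\bigr)$. If
\[ \sum_\lambda\bigl(2m_\lambda g_\lambda-m_\lambda^2\,\nu(f_\lambda)\bigr)=0,\]
then the order is admissible for $B$.
\end{prop}

\begin{proof}
Write $u_i=b_iu$ with $b_i\in eB$. The element $b_ix_\lambda b_j^*$ lies in
$eB_{\leq\lambda}e$ and acts on $V_\lambda$ as $c\,u_i\otimes u_j$. As
$\lambda,i,j$ vary, these elements are obtained from the elements
$c\,u_i\otimes u_j\in\End(V_\lambda)$ by a block unitriangular transformation.
Hence both systems have the same discriminant for the form $\tau(xy)$. By
(J2), this discriminant is
\[ \pm\prod_\lambda f_\lambda^{-m_\lambda^2}
\det\bigl(c\langle u_i,u_j\rangle\bigr)^{2m_\lambda},\]
which is a unit by hypothesis. So the elements $b_ix_\lambda b_j^*$ form an
$\cO$-basis of $eBe$. By triangularity, $e(\gr_\lambda B)e$ is spanned by the
$c\,u_i\otimes u_j$, and Lemma~\ref{local}(b) applies.
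\end{proof}

The second criterion concerns blocks of defect one. The arguments are those
of the theory of Brauer trees; compare \cite{Ge92}.

\begin{lem} \label{pairs}
Assume that $p$ is odd and that $\nu(f_\lambda)=1$ for all characters $\lambda$
of $B$. Then every indecomposable projective $B$-module has a character of the
form $\lambda+\mu$ with $\lambda\neq\mu$.
\end{lem}

\begin{proof}
Let $e$ be a primitive idempotent and $m_\lambda=\dim eV_\lambda$. Embed the
local ring $E=eBe$ in a maximal order $\cM\cong\prod M_{m_\lambda}(\cO)$. The
dual of $\cM$ is $p\cM$, and $E$ is self-dual. So $p\cM\subseteq E$, and
$E/p\cM$ has dimension $\frac12\sum m_\lambda^2$. The radical of $E/p\cM$ has
codimension one and is conjugate to a space of strictly upper triangular
matrices. Hence
$\frac12\sum m_\lambda^2\leq1+\frac12\sum m_\lambda(m_\lambda-1)$, that is,
$\sum m_\lambda\leq2$. Finally, $\tau(e)=\sum m_\lambda/f_\lambda$ lies in
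$\cO$, which excludes the characters $\lambda$ and $2\lambda$.
\end{proof}

\begin{defn} \label{linedef}
A union of $p$-blocks $\{\lambda_0,\ldots,\lambda_r\}$, with algebra $B$, is
the {\em line} $(\lambda_0,\ldots,\lambda_r)$ if $\nu(f_{\lambda_i})=1$ for all
$i$, each $\lambda_{i-1}+\lambda_i$ is the character of a projective
$B$-module, and the character of each $Be_\fC$ is a sum of such characters.
\end{defn}

\begin{prop} \label{line}
For a line, the order $\lambda_0<\cdots<\lambda_r$ is admissible.
\end{prop}

\begin{proof}
No projective module has an irreducible character, since
$1/f_{\lambda_i}\notin\cO$. So there are orthogonal primitive idempotents
$e_1,\ldots,e_r$ such that $Be_i$ has character $\lambda_{i-1}+\lambda_i$. Their
sum $e$ satisfies $BeB=B$, by Proposition~\ref{proj}. We apply
Lemma~\ref{local}(b). There is nothing to check for $\lambda_0$ and
$\lambda_r$, where $\dim eV_\lambda=1$.

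Let $\lambda=\lambda_i$ with $0<i<r$. The modules $e_iBe_{i+1}$ and
$e_{i+1}Be_i$ have rank one; let $x$ and $y$ be generators. By
Remark~\ref{schur}(a), the product $yx$ acts on $e_{i+1}V_\lambda$ by a scalar
of valuation $1$. The elements $e_i,x,y,yx$ lie in $B_{\leq\lambda}$. An element
of the local ring $e_{i+1}Be_{i+1}$ which annihilates $V_{\lambda_{i+1}}$ is not
a unit, so it acts on $e_{i+1}V_\lambda$ by a multiple of $p$. Hence
$e(\gr_\lambda B)e$ is spanned by the images of $e_i,x,y,yx$. It is therefore
the image of $(\cO e_i+\cO y)(\cO e_i+\cO x)$, which is split.
\end{proof}

\begin{exmp} \label{small}
The families, the numbers $f_\lambda$ and the characters of the left cells are
known; see \cite[Chap.~4]{Lu84}, \cite{Lu86}, \cite[Chap.~22]{Lu03} and, for
type $F_4$, \cite{Ge04}. Apart from type $D_n$ and one family in type $E_8$,
only the following cases occur in our setting. In each of them, the characters
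with $\nu(f_\lambda)=0$ can be ignored, by Remark~\ref{schur}(b).

(a) The family has one element and $f_\lambda=1$. This accounts for all
families in types $A_n$ and $B_n$.

(b) The family is $\{\lambda,\mu\}$, with $f_\lambda=f_\mu=2$, and every left
cell has character $\lambda+\mu$. This occurs in type $G_2$ and for the
exceptional families in types $E_7$, $E_8$. For $p=2$ we have the line
$(\lambda,\mu)$.

(c) In types $E_6$, $E_7$, $E_8$, there are families
$\{\lambda_0,\lambda_1,\lambda_2\}$ with all $f_\lambda=2$ and left cell
characters $\lambda_0+\lambda_1$, $\lambda_1+\lambda_2$. For $p=2$ we have the
line $(\lambda_0,\lambda_1,\lambda_2)$.

(d) In the same types, there are families $\{\lambda_1,\ldots,\lambda_5\}$ with
$f_\lambda=3,2,6,3,6$, respectively, and left cell characters
\[ \lambda_1+\lambda_2+\lambda_3,\qquad \lambda_2+\lambda_3+\lambda_4,\qquad
\lambda_3+2\lambda_4+\lambda_5.\]
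For $p=2$ we have the line $(\lambda_2,\lambda_3,\lambda_5)$. For $p=3$,
Lemma~\ref{pairs} splits the last character into $\lambda_3+\lambda_4$ and
$\lambda_4+\lambda_5$, so we have the line
$(\lambda_1,\lambda_3,\lambda_4,\lambda_5)$.

(e) In type $F_4$ there is the family $\{4_1,16_1,6_1,12_1,6_2\}$, with
$f_\lambda=2,2,3,6,3$, respectively, and left cell characters
\[ 4_1+16_1,\qquad 6_1+12_1+16_1,\qquad 6_2+12_1+16_1.\]
We have the lines $(4_1,16_1,12_1)$ for $p=2$ and $(6_1,12_1,6_2)$ for $p=3$.

In each case, the order in which the family is listed is increasing along all
the lines. By Proposition~\ref{line} and Lemma~\ref{local}(a), it is admissible
for $\bJ_\bc$.
\end{exmp}

\section{The families in type $D_n$} \label{sec4}

Let $W$ be of type $D_n$. A character labelled by a degenerate symbol forms a
family as in Example~\ref{small}(a). Any other family $\Lambda_\bc$ is
described as follows, where $2d$ is the number of entries which occur only
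once in its symbols; see \cite[4.6]{Lu84}, \cite{Lu86}, \cite[Chap.~22]{Lu03}.

The characters in $\Lambda_\bc$ correspond to the maps
$\lambda\colon\{1,\ldots,2d\}\to\{\pm1\}$ with $\sum_i\lambda(i)=0$ and
$\lambda(1)=1$. We have $f_\lambda=2^{d-1}$ for all of them. To each left cell
$\fC\subseteq\bc$ is attached a non-crossing perfect matching of
$\{1,\ldots,2d\}$, whose pairs we call the {\em arcs} of $\fC$, and every such
matching occurs. The character of $\fC$ is the sum of the $2^{d-1}$ maps
$\lambda$ which take opposite values at the two ends of each arc. We denote the
set of these maps by $\Lambda(\fC)$.

Given two left cells $\fC,\fC'\subseteq\bc$, draw the arcs of $\fC$ above a
horizontal line and those of $\fC'$ below it. This yields a number of disjoint
simple closed curves, say $k$. An element of $\Lambda(\fC)\cap\Lambda(\fC')$ is
determined by its values at the leftmost points of these curves, and those
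values are arbitrary except at the point $1$. So this set has $2^{k-1}$
elements.

\begin{lem} \label{lemD}
{\rm (a)} Let $t_x\in e_\fC\bJ e_{\fC'}$ and $\lambda\in\Lambda(\fC)$. Then
$t_xt_x^*$ acts on the line $e_\fC V_\lambda$ by $2^{d-k}$ if
$\lambda\in\Lambda(\fC')$, and by $0$ otherwise.

{\rm (b)} For each $i\in\{1,\ldots,2d\}$ there is an element
$\xi_i\in e_\fC\bJ e_\fC$ which acts on $e_\fC V_\lambda$ by $\lambda(i)$, for
all $\lambda\in\Lambda(\fC)$.
\end{lem}

\begin{proof}
(a) The ring $e_\fC\bJ e_\fC$ is a commutative based ring of rank $2^{d-1}$.
Its characters are the maps $\tr_\lambda$ with $\lambda\in\Lambda(\fC)$, and
the Schur relations give $\sum\tr_\lambda(t_w)^2=2^{d-1}$, where $t_w$ runs over
its basis. The Frobenius--Perron character takes positive values on the basis,
and these are integers, so they are all equal to $1$. Hence the basis is a
group $\mathcal G$.

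This group acts on $e_\fC\bJ e_{\fC'}$ by non-negative integer matrices, so it
permutes the basis. The resulting permutation character is the sum of the
distinct characters $\tr_\lambda$ with
$\lambda\in\Lambda(\fC)\cap\Lambda(\fC')$. So the action is transitive, the
stabiliser $\mathcal G_x$ of $t_x$ has order $2^{d-k}$, and
$\lambda\in\Lambda(\fC')$ if and only if $\tr_\lambda$ is trivial on
$\mathcal G_x$. The coefficient of $g\in\mathcal G$ in $t_xt_x^*$ is
$\tau(g^{-1}t_xt_x^*)$. Thus $t_xt_x^*=\sum_{g\in\mathcal G_x}g$, and (a)
follows.

(b) Define $\xi_i\in\Q\otimes e_\fC\bJ e_\fC$ by the stated property. Then
$\xi_1=\xi_i^2=e_\fC$, and $\xi_j=-\xi_i$ if $\{i,j\}$ is an arc. Consider two
arcs of $\fC$ such that either both are outermost, or one is nested directly
inside the other. Their four ends can be paired in a second way so that the
matching remains non-crossing. Let $\{i,j\}$ be one of the new arcs and $\fC'$
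a left cell with the new matching. Then $k=d-1$, and (a) shows that
$t_xt_x^*=e_\fC-\xi_i\xi_j$. So $\xi_i\xi_j\in\bJ$. Any two arcs are linked by
a chain of such pairs, and therefore all $\xi_i$ lie in $\bJ$.
\end{proof}

\begin{prop} \label{typeD}
The lexicographic order on $\Lambda_\bc$, with $-1<1$, is admissible for
$\bJ_\bc$.
\end{prop}

\begin{proof}
Choose a unit vector $w^\lambda_\fC$ in each line $\R\otimes e_\fC V_\lambda$,
where $\lambda\in\Lambda(\fC)$. Fix $\fC,\fC'$ and put
$\Lambda'=\Lambda(\fC)\cap\Lambda(\fC')$. An element $y\in e_\fC\bJ e_{\fC'}$
acts on $V_\lambda$ as $y(\lambda)\,w^\lambda_\fC\otimes w^\lambda_{\fC'}$ with
$y(\lambda)\in\R$, and
\[ \tau(y^*y')=2^{1-d}\sum_{\lambda\in\Lambda'}y(\lambda)\,y'(\lambda).\]
For $\lambda\in\Lambda'$, let $I(\lambda)$ be the set of those leftmost points
$i$ of the $k$ curves for which $\lambda(i)=-1$, and let
$r(\lambda)=|I(\lambda)|$. With $t_x$ as in Lemma~\ref{lemD}, put
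\[ y_\lambda=\prod_{i\in I(\lambda)}(e_\fC-\xi_i)\cdot t_x.\]
If $y_\lambda(\mu)\neq0$, then $I(\mu)\supseteq I(\lambda)$. The first point at
which two elements of $\Lambda'$ differ is the leftmost point of a curve, so
this implies $\mu\leq\lambda$. Moreover,
$y_\lambda(\lambda)^2=2^{d-k+2r(\lambda)}$. Hence the Gram determinant of the
$y_\lambda$ is
\[ \prod_{\lambda\in\Lambda'}2^{1-k+2r(\lambda)}=1,\]
because the average of $r(\lambda)$ is $(k-1)/2$. Since $e_\fC\bJ e_{\fC'}$ has
an orthonormal basis, the $y_\lambda$ form a basis of it. Thus
$e_\fC(\gr_\lambda\bJ_\bc)e_{\fC'}$ is generated by the image of $y_\lambda$.

Let $\deg(\fC,\lambda)$ be the number of arcs of $\fC$ at whose left end
$\lambda$ has the value $-1$. We claim that
\begin{equation*}
d-k+2r(\lambda)=\deg(\fC,\lambda)+\deg(\fC',\lambda).\tag{$*$}
\end{equation*}
This is the degree formula of \cite[\S 2]{BrSt}; here is the argument. Orient
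the curves so that they pass upwards through $i$ exactly when $\lambda(i)=1$.
The arcs counted on the right of ($*$) turn anticlockwise through the angle
$\pi$, and all others turn clockwise. A simple closed curve has total turning
$\pm2\pi$. So a curve with $2m$ arcs and leftmost point $i$ contributes $m-1$
if $\lambda(i)=1$, and $m+1$ otherwise. Summing over the curves gives ($*$).

Put $u_\fC=2^{\deg(\fC,\lambda)/2}\,w^\lambda_\fC$. By ($*$), the lattice
$\gr_\lambda\bJ_\bc$ is spanned by the elements $u_\fC\otimes u_{\fC'}$, where
$\fC,\fC'$ run over the left cells whose character contains $\lambda$. Fix one
such cell $\fC_0$ and a non-zero rational vector $\kappa u_{\fC_0}$, where
$\kappa\in\R$. Applying the rational endomorphisms $u_\fC\otimes u_{\fC_0}$ to
it, we see that all $\kappa u_\fC$ are rational. They span a lattice
$U\subset V_\lambda$. We have $\kappa^2\in\Q$ and
$\gr_\lambda\bJ_\bc=U\otimes\kappa^{-2}U$.
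\end{proof}

\section{The largest family in type $E_8$} \label{sec5}

Let $W$ be of type $E_8$ and let $\bc$ be the two-sided cell with
$\mathbf{a}$-value $16$. Put $G=\fS_5$. The following description was
conjectured by Lusztig \cite[\S 3]{Lu87} and proved in \cite{BFO}.

\medskip
{\em There is an isomorphism of based rings between $\bJ_\bc$ and the
Grothendieck ring $K_G(X\times X)$ of equivariant complex vector bundles under
convolution, where $X$ is a finite $G$-set whose orbits correspond to the left
cells in $\bc$. The stabilisers which occur are, up to conjugacy, the Young
subgroups $\fS_5$, $\fS_4$, $\fS_3\fS_2$, $\fS_2\fS_2$, $\fS_3$, $\fS_2$ and the
dihedral group $D_8$ of order $8$.}
\medskip

The form $\tau$ and the anti-involution $*$ are determined by the based ring
structure, so they are preserved by this isomorphism.

\subsection{The representations} \label{sub51}
Taking the traces of $g\in G$ on the fibres over $X^g\times X^g$, we let a
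bundle act on $\Q[X^g]$. (The traces are integers, because all stabilisers in
$X\times X$ have rational character tables.) This action commutes with the
centraliser $Z(g)$, and $*$ becomes transposition. The irreducible
representations of $\bJ_\bc$ are the non-zero spaces
\[ V_{(g,\sigma)}=\Hom_{Z(g)}(\sigma,\Q[X^g]),\qquad\mbox{with}\qquad
f_{(g,\sigma)}=|Z(g)|/\dim\sigma;\]
see \cite[\S 2]{Lu87}. If $\sigma$ is trivial, this is the space of
$Z(g)$-invariant functions on $X^g$, with its standard form. We name the
characters as follows.
\begin{itemize}
\item For $g=1$ we use partitions of $5$.
\item For $g=(12)$, let $\beta_1,\beta_2,\beta_3$ be given by the trivial, the
$2$-dimensional and the sign character of $Z(g)/\langle g\rangle=\fS_3$.
\item For $g=(12)(34)$, let $\gamma_1,\gamma_2,\gamma_3$ be given by the trivial
character, the non-trivial linear character which is trivial on $(12)$, and the
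restriction of the sign character of $G$.
\item For $g=(123)$, let $\delta_1,\delta_2$ be given by the trivial character
and the restriction of the sign character of $G$.
\item For $g$ of order $i=4,5,6$, let $\eta_i$ be given by the trivial
character.
\end{itemize}
Decomposing the permutation modules on the sets $(G/H)^g$, we obtain the
characters of the left cells; they are the last seven columns of
Table~\ref{tab1}. The degrees of the corresponding characters of $W$ are listed
only for identification.

\begin{table}[htbp]
\caption{The family $\Lambda_\bc$, in increasing order from top to bottom}
\label{tab1}
\[\begin{array}{crr|ccccccc}
\lambda&\mbox{degree}&f_\lambda&\fS_5&\fS_4&\fS_3\fS_2&D_8&\fS_2\fS_2&\fS_3&\fS_2\\
\hline
\eta_5&420&5&1&.&.&.&.&.&.\\
\eta_6&2016&6&1&.&1&.&.&.&.\\
\delta_1&3150&6&1&1&1&.&.&1&.\\
\delta_2&1134&6&.&1&.&.&.&1&.\\
\gamma_3&168&8&.&.&.&1&.&.&.\\
\eta_4&1344&4&1&1&.&1&.&.&.\\
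\gamma_1&4200&8&1&1&1&2&1&.&.\\
\gamma_2&2688&8&.&.&1&.&1&.&.\\
\beta_1&7168&12&1&1&2&1&2&1&1\\
\beta_2&5600&6&.&1&1&1&2&2&2\\
{[5]}&4480&120&1&1&1&1&1&1&1\\
{[41]}&5670&30&.&1&1&1&2&2&3\\
{[32]}&4536&24&.&.&1&1&2&1&3\\
{[221]}&1400&24&.&.&.&1&1&.&2\\
{[311]}&1680&20&.&.&.&.&1&1&3\\
\beta_3&448&12&.&.&.&.&.&1&1\\
{[2111]}&70&30&.&.&.&.&.&.&1
\end{array}\]
\end{table}

We order $\Lambda_\bc$ as in the table. Observe that $[221]$ comes before
$[311]$, and that $\beta_3$ is separated from $\beta_1$ and $\beta_2$.

Two kinds of elements of $\bJ_\bc$ will be used. The trivial line bundle on a
$G$-stable subset of $X\times X$ acts on each $\Q[X^g]$ by the incidence matrix
of that subset. A virtual character $\theta$ of $H$ defines a virtual bundle
$[\theta]$ on the diagonal of an orbit $G/H$, which multiplies a $g$-fixed
point $hH$ by $\theta(h^{-1}gh)$.

\begin{lem} \label{index}
Let $B$ be the algebra of a union of $p$-blocks consisting of pairs
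$(g,\sigma)$ in which $g$ is a $p$-element. Let $\fC,\fC'$ be left cells with
stabilisers $H\subseteq H'$, where $[H':H]$ is prime to $p$. Then $Be_{\fC'}$
is isomorphic to a direct summand of $Be_\fC$. This summand is cut out by a
$*$-invariant idempotent, which acts on functions on $(G/H)^g$ as the
orthogonal projection onto those pulled back from $(G/H')^g$.
\end{lem}

\begin{proof}
Let $\pi\in e_{\fC'}Be_\fC$ be given by the graph of $G/H\to G/H'$. Then
$\pi\pi^*$ multiplies a $g$-fixed point by the number of $g$-fixed points in
its fibre. This number is congruent to $[H':H]$ modulo $p$. So all eigenvalues
of $\pi\pi^*$ are units, and $\pi\pi^*$ is invertible in $e_{\fC'}Be_{\fC'}$. The
required idempotent is $\pi^*(\pi\pi^*)^{-1}\pi$.
\end{proof}

\subsection{The blocks of defect one} \label{sub52}
Let $\Lambda_0$ be the set
\[ \{\gamma_3,\ \eta_4,\ \gamma_1,\ \gamma_2,\ \beta_1,\ [5],\ [32],\ [221],\
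[311],\ \beta_3\}.\]

\begin{lem} \label{blocks}
The set $\Lambda_0$ is a union of $2$-blocks. Apart from $\Lambda_0$ for $p=2$,
the characters with $\nu(f_\lambda)>0$ are distributed among the following
lines:
\begin{align*}
p=2:&\quad(\eta_6,\delta_1,\delta_2),\quad(\beta_2,[41],[2111]);\\
p=3:&\quad(\eta_6,\beta_1,\beta_2,\beta_3),\quad
(\delta_1,[5],[221],[2111]),\quad(\delta_2,[41],[32]);\\
p=5:&\quad(\eta_5,[5],[41],[311],[2111]).
\end{align*}
\end{lem}

\begin{proof}
Two characters lie in different $p$-blocks if a central element of $\bJ_\bc$
acts on them by scalars which are incongruent modulo $p$. A character $\chi$ of
$G$, placed on the diagonal of $X\times X$, acts on $V_{(g,\sigma)}$ by
$\chi(g)$. These elements separate the classes of the $p'$-parts of $g$. For a
conjugacy class $\mathcal K$ of $G$, the direct image of the trivial bundle
under the map $\mathcal K\times X\to X\times X$, $(h,x)\mapsto(hx,x)$, acts on
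$\Q[X^g]$ as the sum of the elements of $\mathcal K\cap Z(g)$. So it is central
too.

If $\mathcal K$ is the class of $3$-cycles, the scalars on
$\beta_2,[41],[2111]$ are $-1,5,5$, and those on $\Lambda_0$ are even. If
$\mathcal K$ is the class of transpositions, the scalars on
$\delta_1,[5],[221],[2111]$ are $1,10,-2,-5$, and those on $\delta_2,[41],[32]$
are $-1,5,2$. Together with Remark~\ref{schur}(b), this shows that all the sets
in the statement are unions of $p$-blocks.

By Table~\ref{tab1}, the part of each column which belongs to one of these
sequences is a sum of pairs of consecutive terms. It remains to see that each
such pair is the character of a projective module. By Lemma~\ref{index},
applied to $\fS_2\subset\fS_3$, the difference of the last two columns is
projective on $(\beta_2,[41],[2111])$ for $p=2$, and on the sequence for $p=5$.
It equals $[41]+[2111]$ and $[41]+2[311]+[2111]$, respectively. Now every pair
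of consecutive terms either occurs by itself, in a column or in one of these
two differences, or it belongs to an odd prime and is part of such a character
of the form $\lambda+2\mu+\kappa$. In the latter case, Lemma~\ref{pairs} splits
that character into $\lambda+\mu$ and $\mu+\kappa$.
\end{proof}

\subsection{The remaining part at $p=2$} \label{sub53}
Let $p=2$ and let $B$ be the algebra of $\Lambda_0$. Elements of $\bJ_\bc$ will
be replaced by their components in $B$ without further notice. We fix five
orbits $X_1,\ldots,X_5$ in $X$, with stabilisers $\fS_5$, $\fS_3\fS_2$, $D_8$,
$\fS_2\fS_2$, $\fS_3$. Thus:
\begin{itemize}
\item $X_1$ is a point;
\item $X_2$ is the set of $2$-subsets $P$ of $\{1,\ldots,5\}$;
\item $X_3$ is the set of unordered pairs $\{P,P'\}$ of disjoint $2$-subsets;
\item $X_4$ is the set of ordered pairs $(P,P')$ of disjoint $2$-subsets;
\item $X_5$ is the set of ordered pairs $(a,b)$ of distinct points.
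\end{itemize}
Let $e_1,e_2,e_5\in B$ be the idempotents of the left cells belonging to
$X_1,X_2,X_5$. Let $e_3$ and $e_4$ be obtained from the idempotents of $X_3$ and
$X_4$ by subtracting those of Lemma~\ref{index}, for $D_8\subset\fS_5$ and
$\fS_2\fS_2\subset\fS_3\fS_2$, respectively. The $e_i$ are orthogonal and
$*$-invariant, and the modules $Be_i$ have the characters
\begin{align*}
Q_1&=\eta_4+\gamma_1+\beta_1+[5],&
Q_2&=\gamma_1+\gamma_2+2\beta_1+[5]+[32],\\
Q_3&=\gamma_3+\gamma_1+[32]+[221],&
Q_4&=[32]+[221]+[311],\\
Q_5&=\beta_1+[5]+[32]+[311]+\beta_3.
\end{align*}
On $\Lambda_0$, the seven columns of Table~\ref{tab1} are $Q_1$, $Q_1$, $Q_2$,
$Q_1+Q_3$, $Q_2+Q_4$, $Q_5$ and $2Q_4+Q_5$. Hence $e=e_1+\cdots+e_5$ satisfies
$BeB=B$, by Proposition~\ref{proj}.

\begin{lem} \label{princ}
The order of Table~\ref{tab1} is admissible for $B$.
\end{lem}

\begin{proof}
We specify the data of Proposition~\ref{disc}. In each case the vectors $u_i$
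will be orthogonal, so we only record the numbers $c\langle u_i,u_i\rangle$,
which we call their {\em norms}. If $x_\lambda$ is one of the idempotents $e_j$
and $u_i=yu$, then the norm of $u_i$ is the eigenvalue of $y^*y$ on $u$.

\smallskip
{\em The characters $\gamma_3$ and $\eta_4$.} Take
$x_\lambda=f_\lambda z_\lambda e$; see Remark~\ref{schur}(b). The norms are $8$
and $4$, respectively.

\smallskip
{\em The character $\gamma_1$.} Let $\epsilon$ be the sign of the action of the
stabiliser of $\{P,P'\}\in X_3$ on its two members, and take
$x_\lambda=[1-\epsilon]$. This element vanishes at $g=1$ and at $g=(12)$, and
$\gamma_2$ does not occur in $X_3$. So $x_\lambda\in B_{\leq\lambda}$. The
element $g=(12)(34)$ has three fixed points in $X_3$, and it interchanges $P$
and $P'$ for two of them. Let $u$ be the sum of these two points. Then
$x_\lambda$ acts on $V_\lambda$ as $u\otimes u$. The trivial bundles on
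$X_1\times X_3$ and $X_2\times X_3$ send $u$ to the constant function $2$ on
$X_1^g$ and on $X_2^g$. These have norms $4$ and $8$. The vector $e_3u$ is the
component of $u$ orthogonal to the constant functions on $X_3^g$, and has norm
$2-4/3=2/3$.

\smallskip
{\em The character $\gamma_2$.} The stabiliser of $P\in X_2$ has the sign
characters $\sgn_P$ and $\sgn_{P^c}$ of its actions on $P$ and on the
complement of $P$. Take $x_\lambda=[(1-\sgn_P)(1-\sgn_{P^c})]$. It vanishes at
$g=1$ and at $g=(12)$, and it acts on $e_2V_\lambda$ by $4$. The norm is $4$.

\smallskip
{\em The character $\beta_1$.} Take $x_\lambda=[1-\sgn_P]$ on $X_2$. It vanishes
at $g=1$, and $\beta_3$ does not occur in $X_2$. So
$x_\lambda\in B_{\leq\lambda}$. At $g=(12)$ it acts as $2\,u\otimes u$, where $u$
is the point $P=\{1,2\}$. The stabiliser of $P$ is $Z(g)$. So, for any
$y\in X^g$, the trivial bundle on the $G$-orbit of $(y,P)$ sends $u$ to the
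characteristic function of the $Z(g)$-orbit of $y$. The $Z(g)$-orbits on
$X_1^g$, $X_2^g$, $X_5^g$ have sizes $1$; $1,3$; $6$. The norms are $2,2,6,12$.

\smallskip
{\em The character $[5]$.} Take $x_\lambda=e_1$. The constant functions on
$X_1$, $X_2$, $X_5$ lie in $Bu$ and have norms $1,10,20$.

\smallskip
{\em The character $[32]$.} Take $x_\lambda=e_2$, so that $u$ has norm $1$. For
the incidence map $y\colon\Q[X_2]\to\Q[X_3]$, the operator $y^*y-3$ is the
adjacency matrix of the Petersen graph. Its eigenvalue on $[32]$ is $1$. This
gives a vector of norm $4$ in $e_3V_\lambda$. The module $e_4Be_2$ has rank
one, since $[32]$ is the only common constituent of $Q_2$ and $Q_4$. By
Remark~\ref{schur}(a), a generator gives a vector in $e_4V_\lambda$ whose norm
has valuation $\nu(f_\lambda)=3$. Pulling back along the two-to-one map
$X_5\to X_2$ gives a vector of norm $2$ in $e_5V_\lambda$.

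\smallskip
{\em The character $[221]$.} Take $x_\lambda=e_3$. Pulling back along the
two-to-one map $X_4\to X_3$, we obtain the norms $1,2$.

\smallskip
{\em The character $[311]$.} Take $x_\lambda=e_4$. Identify $X_4$ with the set
of pairs $(\{a,b\},c)$ of a $2$-subset and a point outside it. Define
$y\colon\Q[X_5]\to\Q[X_4]$ by $(yF)(\{a,b\},c)=F(a,c)+F(b,c)$. The constituent
$[311]$ of $\Q[X_5]$ consists of the antisymmetric functions $F$ with
$\sum_aF(a,c)=0$ for all $c$. For such $F$ we have
\[ \langle yF,yF\rangle=\sum_c\Bigl(2\sum_aF(a,c)^2+
\bigl(\sum_aF(a,c)\bigr)^2\Bigr)=2\langle F,F\rangle.\]
Since $[311]$ occurs once in both modules, $yy^*$ acts on $e_4V_\lambda$ by $2$.
The vectors $u$ and $y^*u$ have norms $1,2$.

\smallskip
{\em The character $\beta_3$.} Take $x_\lambda=e_5$. The norm is $1$.

\smallskip
In the last five cases, $\lambda$ is the largest constituent of the relevant
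$Q_j$ and has multiplicity one in it, so $x_\lambda=e_j$ is a legitimate choice.
Altogether we obtain the following values.
\[\begin{array}{c|cccccccccc}
\lambda&\gamma_3&\eta_4&\gamma_1&\gamma_2&\beta_1&[5]&[32]&[221]&[311]&\beta_3\\
\hline
m_\lambda&1&1&3&1&4&3&4&2&2&1\\
g_\lambda&3&2&6&2&5&3&6&1&1&0\\
\nu(f_\lambda)&3&2&3&3&2&3&3&3&2&2\\
\hline
2m_\lambda g_\lambda-m_\lambda^2\nu(f_\lambda)&3&2&9&1&8&-9&0&-8&-4&-2
\end{array}\]
The last row sums to $0$, so Proposition~\ref{disc} applies.
\end{proof}

\begin{prop} \label{typeE}
The order of Table~\ref{tab1} is admissible for $\bJ_\bc$.
\end{prop}

\begin{proof}
The order is increasing along each line of Lemma~\ref{blocks}. Now combine
Remark~\ref{schur}(b), Proposition~\ref{line}, Lemma~\ref{princ} and
Lemma~\ref{local}(a).
\end{proof}

\section{Cellular bases} \label{sec6}

We return to an arbitrary finite Weyl group $W$ and an arbitrary weight
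function $L\colon W\to\Gamma$. Following \cite[Definition~1.1]{GrLe}, a
{\em cell datum} for $(\bH,*)$ consists of a partial order $\trianglelefteq$ on
a set $\Lambda$, finite sets $M(\lambda)$, and elements
$C^\lambda_{\mathfrak s,\mathfrak t}\in\bH$ ($\lambda\in\Lambda$ and
$\mathfrak s,\mathfrak t\in M(\lambda)$) such that:
\begin{itemize}
\item[(C1)] the $C^\lambda_{\mathfrak s,\mathfrak t}$ form an $A$-basis of $\bH$;
\item[(C2)] $(C^\lambda_{\mathfrak s,\mathfrak t})^*=
C^\lambda_{\mathfrak t,\mathfrak s}$;
\item[(C3)] for $h\in\bH$, the product $hC^\lambda_{\mathfrak s,\mathfrak t}$ is
congruent to
$\sum_{\mathfrak s'}r_h(\mathfrak s',\mathfrak s)C^\lambda_{\mathfrak s',\mathfrak t}$
modulo the span of the basis elements with superscript $\mu\triangleleft\lambda$,
where the coefficients $r_h(\mathfrak s',\mathfrak s)\in A$ do not depend on
$\mathfrak t$.
\end{itemize}

\begin{thm} \label{main}
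Let $W$ be a finite Weyl group and $L\colon W\to\Gamma$ any weight function.
Then $(\bH,*)$ has a cell datum over $A=\Z[\Gamma]$, where $\Lambda$ is the set
of irreducible characters of $W$ and $|M(\lambda)|=\lambda(1)$.
\end{thm}

\begin{proof}
Cell data are preserved by extension of scalars. They are also preserved by
tensor products, if one takes the product of the partial orders. By
Example~\ref{univ}, we may therefore assume that $W$ is irreducible and
$L=L_0$, as in Section~\ref{sec2}.

By Example~\ref{small} and Propositions~\ref{typeD} and~\ref{typeE}, each family
$\Lambda_\bc$ has a total order $<$ which is admissible for $\bJ_\bc$. For
$\mu\in\Lambda_{\bc'}$ and $\lambda\in\Lambda_\bc$, we put
$\mu\triangleleft\lambda$ if either $\bc'$ is strictly below $\bc$ for
$\leq_\cLR$, or $\bc'=\bc$ and $\mu<\lambda$. With the basis of
Proposition~\ref{cellJ}, we define
\[ C^\lambda_{\mathfrak s,\mathfrak t}=
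\iota(c^\lambda_{\mathfrak s,\mathfrak t}).\]
The map $\iota$ is bijective and commutes with $*$, so (C1) and (C2) hold. Let
$h\in\bH$. By (J4), the product $hC^\lambda_{\mathfrak s,\mathfrak t}$ differs
from $\iota(\phi(h)c^\lambda_{\mathfrak s,\mathfrak t})$ by a combination of
elements $\bC_y$ with $y$ strictly below $\bc$. Each such $\bC_y$ is a
combination of basis elements with superscript $\mu\triangleleft\lambda$. Now
Proposition~\ref{cellJ}, extended $A$-linearly and applied to $x=\phi(h)$, yields
(C3).
\end{proof}

For irreducible $W$ and $L=L_0$, the basis has the same shape as in
\cite{Ge07}, \cite{Ge09}: each element is an integral combination of
Kazhdan--Lusztig basis elements from one two-sided cell. What is new is that
the change of basis is invertible over $\Z$. The price is that the partial
order now also compares characters within a family. The cell module
$S^\lambda$ is $A\otimes U_\lambda$, with $\bH$ acting through $\phi$, so these
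modules are $A$-forms of the generic irreducible representations.

\begin{cor} \label{final}
Let $W$ be a finite Weyl group, $k$ a commutative ring and $A\to k$ a ring
homomorphism. Then $\bH_k=k\otimes_A\bH$ is cellular. In particular, the group
ring $\Z W$ is cellular with respect to $w\mapsto w^{-1}$.

If $k$ is a field, of any characteristic, then the simple $\bH_k$-modules
$D^\mu$ are absolutely irreducible and are labelled by a subset of $\Lambda$.
The multiplicity of $D^\mu$ in $k\otimes_AS^\lambda$ is $1$ if $\lambda=\mu$, and
it is $0$ unless $\lambda\trianglelefteq\mu$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{main} by extension of scalars.
The others hold for every cellular algebra over a field; see
\cite[Theorem~3.4 and Prop.~3.6]{GrLe}.
\end{proof}

\begin{rem} \label{noncrys}
We have only treated Weyl groups. For the non-crystallographic finite Coxeter
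groups one can ask the same question over the ring of integers of the splitting
field. We do not know the answer in type $H_4$, where the largest family has no
description like the one used in Section~\ref{sec5}.
\end{rem}

\end{document}
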